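\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\N{\mathcal N}
\def\B{\mathcal B_h}
\def\one{\mathbf 1}
\def\e{\varepsilon}
\def\dd{\,\mathrm d}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{\textbf{Multiplicative convolutions and fractal uncertainty\\ in the plane}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dyatlov conjectured that any two porous subsets of the plane satisfy a fractal uncertainty principle for the phase $\log|x-y|$. We prove this for all porous sets whose weak tangents contain few lines. These include arbitrary quasicircles, and arbitrary regular sets of dimension up to an absolute constant larger than $1$.
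\end{abstract}

\section{Introduction}

This paper concerns a conjecture of Dyatlov \cite[\S6.1]{Dya} on the fractal uncertainty principle in $\R^2=\C$. For the Fourier transform the principle fails in the plane, as two orthogonal segments show. The conjecture predicts that the phase coming from hyperbolic geometry has no such obstruction.

We write $D(x,r)$ for a closed disc and $X(r)$ for the closed $r$-neighbourhood of a set $X$. The set $X$ is \textbf{$\nu$-porous on scales $a$ to $a'$} if every disc of radius $r\in[a,a']$ contains a disc of radius $\nu r$ disjoint from $X$. It is \textbf{porous} if this holds for some $\nu>0$ and all $r\in(0,1]$. Fix $b\in C_c^\infty(\{(x,y)\in\C^2:x\ne y\})$ and put
\[
\B f(x)=\frac1h\int_\C|x-y|^{i/h}\,b(x,y)f(y)\dd y,\qquad 0<h<1.
\]
The conjecture states that $\|\one_X\B\one_Y\|_{L^2\to L^2}=O(h^\beta)$, with $\beta=\beta(\nu)>0$, whenever $X,Y$ are $\nu$-porous on scales $h$ to $1$.

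A \textbf{weak tangent} of a compact set $X$ is a limit, in the local Hausdorff topology, of sets $(X-x_j)/r_j$ with $x_j\in\C$ and $r_j\to0$.

\begin{thm}\label{thm:compact}
There is an absolute constant $\sigma>0$ with the following property. Let $X,Y\subset\C$ be compact and porous. Assume that in each weak tangent of $X$ or of $Y$, the union of all complete lines has Hausdorff dimension less than $1+\sigma$. Then there is $\beta>0$ such that
\[
\|\one_{X(h)}\B\one_{Y(h)}\|=O(h^\beta).
\]
\end{thm}

\begin{rem}
The hypothesis holds for every Ahlfors regular set of dimension less than $1+\sigma$, and for every quasicircle, whatever its dimension (see the Appendix). It also holds for two orthogonal segments, so the theorem is false for the Fourier transform.
\end{rem}

\begin{rem}
We do not prove the whole conjecture. The case left open is that of a weak tangent containing a family of lines of dimension at least $\sigma$, as for the product of an interval and a large Cantor set. The constant $\sigma$ is not explicit.
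\end{rem}

The uncertainty principle for $\B$ was introduced by Dyatlov and Zahl \cite{DZ} to study resonances of hyperbolic manifolds. On the line it holds for all porous sets, by Bourgain and Dyatlov \cite{BD18}. In higher dimensions, after work of Han and Schlag \cite{HS}, Cohen \cite{Coh} proved it when one set is porous along every line; see \cite{KM} for nonlinear phases and \cite{BF} for a short proof. This covers limit sets of quasi-Fuchsian groups of dimension larger than $1$ (see \cite{JZZ}), but it allows no line in any weak tangent of that set. Backus, Leng and Tao \cite{BLT} improved the volume bound for regular sets which are non-orthogonal at all scales. The hypotheses of these theorems exclude orthogonal segments. Ours do not, and the gain has to come from the curvature of the phase.

Theorem \ref{thm:compact} follows from a uniform version, in which the sets may depend on $h$. A point $x$ is \textbf{$\e$-straight for $X$ at scale $r$} if $X(\e r)$ contains a segment with midpoint $x$ and half-length $r/\e$. Otherwise $x$ is \textbf{$\e$-blocked}: each line through $x$ has a point in $D(x,r/\e)$ at distance more than $\e r$ from $X$.

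\begin{thm}\label{thm:uniform}
There is an absolute constant $\sigma>0$ such that, given $\nu,\e\in(0,1)$ and $L\ge2$, there is $\beta>0$ for which the following holds. Suppose that both $E=X$ and $E=Y$ satisfy:

(i) $E$ is $\nu$-porous on scales $h$ to $1$;

(ii) in any disc of radius $r\in[h,1]$, the points of $E$ which are $\e$-straight for $E$ at scale $r$ can be covered by $L^{1+\sigma}$ discs of radius $r/L$.

Then $\|\one_X\B\one_Y\|\ll_{b,\nu,\e,L}h^\beta$.
\end{thm}

The heart of the proof is an estimate for sets of dimension one. We call $X$ \textbf{$K$-thin} if, for $h\le r\le r'\le1$, its intersection with any disc of radius $r'$ can be covered by $Kr'/r$ discs of radius $r$.

\begin{thm}\label{thm:thin}
There are absolute constants $c,C>0$ such that any two $K$-thin sets $X,Y\subset\C$ satisfy
\[
\|\one_X\B\one_Y\|\ll_b K^Ch^c .
\]
\end{thm}

\begin{rem}
For regular sets of dimension close to $1$, the exponent is thus independent of the regularity constants. On the line, where the critical dimension is $1/2$, such estimates are due to Cohen and Dyatlov \cite{CDa,CDb}. In the plane there is a new difficulty: sets of the critical dimension can lie near a circle, where the sum-product phenomenon of $\C$ fails.

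We use the Fourier decay of multiplicative convolutions on $\C$, due to Li \cite{Li}. Its real counterpart \cite{Bou} was first applied to fractal uncertainty in \cite{BD17}.
\end{rem}

\subsection*{Notation}
Both $A\ll B$ and $A=O(B)$ mean $|A|\le CB$ with a constant $C$ independent of $h$ and of the sets. All sets are Borel, and $h$ is small. A \emph{strip} of width $t$ is the region between two parallel lines at distance $t$. Lines count as circles.

\section{Uncertainty estimates for thin sets}\label{sec:thin}

In this section $\hat\eta(\xi)=\int e^{i\re(\xi z)}\dd\eta(z)$, and $\eta_k$ is the $k$-fold multiplicative convolution of a measure $\eta$ on $\C$. We will use the following result; see also \cite{HdS}.

\begin{prop}[{\cite[Appendix]{Li}}]\label{prop:li}
For $\kappa>0$ there are $\e_0,\e_1\in(0,1/2)$ and $k\in\mathbb N$ such that, for small $\delta$, the following is true. Let $\eta$ be a probability measure on $\{1/2\le|z|\le2\}$ giving mass at most $\delta^{-\e_0}\rho^\kappa$ to every strip of width $2\rho$, for all $\rho\ge\delta$. Then $|\hat\eta_k(\xi)|\le\delta^{\e_1}$ when $|\xi|=2\pi/\delta$.
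\end{prop}

Multiplying a kernel on a product of two fixed discs by a function bounded in $C^\infty$ increases the operator norm by at most a bounded factor. To see this, expand the function in a Fourier series. We refer to this as \emph{removing a smooth factor}.

By a partition of unity, a similarity of $\C$ and the removal of $b$, we may therefore assume the \textbf{standard position}
\[
X\subset D(0,1/100),\qquad Y\subset D(1,1/100),\qquad b=1\text{ on }X\times Y.
\]
Let $m$ be $h^{-1}$ times Lebesgue measure. The quantity to estimate is the norm $\N(X,Y)$ of the kernel $|x-y|^{i/h}$ from $L^2(Y,m)$ to $L^2(X,m)$. Both $\N$ and $\N^2$ are subadditive in each set.

For the rest of this section $X,Y$ are $K$-thin, and we may suppose $K\ge\log(1/h)$. Then $m(X\cap D(x,t))\ll Kt$ for $t\ge h$, and likewise for $Y$. In particular
\begin{equation}\label{eq:trivial}
\N(X,Y)\le\big(m(X)m(Y)\big)^{1/2}\ll K .
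\end{equation}

\subsection{A fourth moment bound}

Fourth moments were used for uncertainty principles in \cite{DZ,CDa,CDb}. We take them on cells where the phase is bilinear.

Let $R\ge1$ and $r,r'\le1/R$ satisfy $rr'=hR$. Let $I$ run over the squares of the grid of side $r$ with $m(X\cap I)>0$. Let $J$ run over those of side $r'$ with $m(Y\cap J)>0$. Choose $x_I\in X\cap I$ and $y_J\in Y\cap J$, and put $\lambda_{IJ}=(x_I-y_J)^{-2}$.

Let $\mu_I$ be the image of $r^{-1}m|_{X\cap I}$ under $x\mapsto(x-x_I)/r$, and define $\mu_J$ in the same way from $Y$ and $r'$. These measures live on $D(0,2)$ and give mass $O(Kt)$ to discs of radius $t\ge1/R$. Write $|\mu|$ for the total mass of $\mu$, and $\tilde\mu$ for the additive convolution of $\mu$ with its reflection.

Fix a smooth even probability density $P$ on $D(0,1)$ with $\hat P\ge0$ everywhere and $\hat P\ge1/2$ on $D(0,10)$. Put
\[
P_R(w)=R^2P(Rw),\qquad v_J=\tilde\mu_J*P_R,\qquad F_I(w)=|\hat\mu_I(Rw)|^2 .
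\]
The function $v_J$ is supported in $D(0,5)$, and $v_J,\hat v_J\ge0$. For $t\ge1/R$ and $1\le T\le R$ we have
\begin{equation}\label{eq:v}
v_J\ll K^2R,\quad\int_{D(0,t)}v_J\ll K^2t,\quad\int\hat v_J\ll K^2R,\quad\int_{D(0,T)}\hat v_J\ll K^2T .
\end{equation}
The last bound comes from $\int_{D(0,10T)}|\hat\mu|^2\ll\tilde\mu*P_T(0)\ll K|\mu|T$. The same inequality gives
\begin{equation}\label{eq:F}
\int_{D(0,6)}F_I^2\ll K^3|\mu_I|/R .
\end{equation}
Finally, for two squares $J,J'$, define
\begin{gather*}
z(x)=\frac{x-y_{J'}}{x-y_J}=1+\frac{y_J-y_{J'}}{x-y_J},\qquad \eta=(z^2)_*(m|_X),\\
Q_{JJ'}=\frac1R\iint v_J(w)\,v_{J'}(\omega w)\dd w\dd\eta(\omega).
\end{gather*}
Note that $|z-1|\le1/40$ on $X$. If $|y_J-y_{J'}|\ge\theta$, then
\begin{equation}\label{eq:eta}
\eta(D(\omega,t))\ll Kt/\theta\qquad(t\ge h).
\end{equation}

\begin{lem}\label{lem:moment}
For every $\theta\in[1/R,1]$,
\begin{align}
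\N(X,Y)^4&\ll K^2\sum_{I,J}rr'\int F_I(\lambda_{IJ}w)\,v_J(w)\dd w,\label{eq:four}\\
\N(X,Y)^8&\ll K^{O(1)}\Big(\theta+\max_{|y_J-y_{J'}|\ge\theta}Q_{JJ'}\Big).\label{eq:eight}
\end{align}
\end{lem}

\begin{proof}
Write $x=x_I+ra$ and $y=y_J+r'w$. Up to a function of $a$ and a function of $w$, Taylor's formula gives
\[
h^{-1}\log|x-y|=R\re(\lambda_{IJ}aw)+O(R(r+r')),
\]
with an error bounded in $C^\infty$. We remove this smooth factor and bound the operator norm by the Schatten $4$-norm. We obtain $\N(X\cap I,Y\cap J)^2\ll rr'\tau_{IJ}^{1/2}$, where
\[
\tau_{IJ}=\int|\hat\mu_J(R\lambda_{IJ}a)|^2\dd\tilde\mu_I(a)\le2\int\hat v_J(R\lambda_{IJ}a)\dd\tilde\mu_I(a)=2\int F_I(\lambda_{IJ}w)v_J(w)\dd w .
\]
Since $\sum_{I,J}rr'\ll K^2$, summation and Cauchy--Schwarz give \eqref{eq:four}.

Put $G_I(w)=\sum_Jr'v_J(w/\lambda_{IJ})$. The sum in \eqref{eq:four} is $\ll\sum_Ir\int F_IG_I$. By \eqref{eq:F} and Cauchy--Schwarz, its square is $\ll K^4R^{-1}\sum_Im(X\cap I)\|G_I\|_2^2$. This is true for every choice of the points $x_I$. Choose $x_I$ uniformly at random in $X\cap I$, expand $\|G_I\|_2^2$ and take expectations. This gives
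\[
\N(X,Y)^8\ll K^8\sum_{J,J'}r'^2Q_{JJ'}.
\]
By \eqref{eq:v} we always have $Q_{JJ'}\ll K^5$. By thinness, $O(K^2\theta/r'^2)$ pairs satisfy $|y_J-y_{J'}|<\theta$. This proves \eqref{eq:eight}.
\end{proof}

\subsection{Sets away from circles}

\begin{lem}\label{lem:away}
For $\kappa\in(0,1]$ there is $c(\kappa)>0$ such that the following holds. Let $1\le R\le h^{-1/3}$ and $A\ge K$. Assume that for every $y\in Y$, the image of $m|_X$ under $x\mapsto1/(x-y)$ gives mass at most $At^\kappa$ to each strip of width $t\ge R^{-3}$. Then
\[
\N(X,Y)\ll_\kappa A^{O(1)}R^{-c(\kappa)}.
\]
\end{lem}

\begin{proof}
Take $\e_0,\e_1,k$ from Proposition \ref{prop:li} for the exponent $\kappa/4$, and put $\e'=\e_0/5$. By \eqref{eq:trivial} we may assume that $R$ is large, $A\le R^{\e'}$ and $m(X)\ge R^{-\e'}$. We apply \eqref{eq:eight} with $r=r'=(hR)^{1/2}$ and $\theta=R^{-\e'}$. Fix $J,J'$ with $|y_J-y_{J'}|\ge\theta$, and let $\bar\eta=\eta/|\eta|$.

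Let $R^{-3}\le t\le1$. By \eqref{eq:eta}, discs of radius $t$ have $\bar\eta$-mass $O(R^{3\e'}t)$. If $\arg z^2$ lies in an interval of length $t$ modulo $\pi$, then $1/(x-y_J)$ lies in a strip of width $O(t/\theta)$. This event therefore has $\bar\eta$-mass $O(R^{3\e'}t^\kappa)$. For a strip $S$ of width $t$, Cauchy--Schwarz now gives
\[
\bar\eta_2(S)^2\le\iint\bar\eta(\omega_1^{-1}S\cap\omega_2^{-1}S)\dd\bar\eta(\omega_1)\dd\bar\eta(\omega_2)\ll R^{3\e'}t^{\kappa/2}.
\]
Indeed, either the two strips make an angle at most $t^{1/2}$, or their intersection has diameter $O(t^{1/2})$. Proposition \ref{prop:li}, applied to $\bar\eta_2$, yields
\begin{equation}\label{eq:decay}
|\widehat{\bar\eta_{2k}}(\xi)|\ll R^{-\e_1/2}\qquad(R^{1/2}\le|\xi|\le R^3).
\end{equation}

Let $Tv(w)=\int v(\omega w)\dd\bar\eta(\omega)$, and put $v=v_{J'}$ and $u=T^{2k}v$. The function $u$ has bounded support and satisfies the first two bounds of \eqref{eq:v}. By Fourier inversion,
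\[
u(w)\ll\int\hat v(\xi)\,|\widehat{\bar\eta_{2k}}(\xi w)|\dd\xi .
\]
Suppose $R^{-1/4}\le|w|\ll1$. The range $|\xi|\le R^{3/4}$ contributes $O(K^2R^{3/4})$, by \eqref{eq:v}. The range $|\xi|\ge R^2$ contributes $O(K^2)$, by the decay of $\hat P$. In between we use \eqref{eq:decay}. Hence $u(w)\ll K^2R^{1-\e_1/2}$. Using \eqref{eq:v} on $D(0,R^{-1/4})$, we conclude that
\[
\|u\|_2^2\ll K^4R^{1-\e_1/2},\qquad\text{whereas}\qquad\|v_J\|_2^2,\ \|v\|_2^2\ll K^4R .
\]
Multiplications by complex numbers commute, so $T$ is a normal operator on $L^2(\C)$. The spectral theorem gives $\|Tv\|^{2k}\le\|T^{2k}v\|\,\|v\|^{2k-1}$. Therefore
\[
Q_{JJ'}=R^{-1}|\eta|\,\langle v_J,Tv\rangle\ll K^5R^{-\e_1/8k},
\]
and \eqref{eq:eight} concludes the proof.
\end{proof}

\subsection{Sets near a circle}

If both sets lie near one circle, the measures $\eta$ are almost real and Proposition \ref{prop:li} does not apply. We show instead that the only significant part of $Y$ follows the tangent direction of the circle through all scales, down to $h$. That part is far from orthogonal to $X$.

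\begin{lem}\label{lem:same}
Let $1\le R\le h^{-1/3}$. If $X,Y\subset\Gamma(R^{-2})$ for a circle $\Gamma$, then
\[
\N(X,Y)\ll K^{O(1)}R^{-1/192}.
\]
\end{lem}

\begin{proof}
We may assume that $X,Y$ are nonempty, that $R$ is a large power of $4$ and that $R\ge K^{100}$. The radius of $\Gamma$ is then at least $0.48$. Fix $x_*,y_*\in\Gamma$ within $R^{-2}$ of $X$ and $Y$ respectively. Let $e_X,e_Y$ be unit tangent vectors at these points. A chord makes equal angles with the tangents at its ends, so
\begin{equation}\label{eq:chord}
(x_*-y_*)^{-2}e_Xe_Y\in\R .
\end{equation}

\textbf{Parts which are not flat.} Let $Y'\subset Y$ and $hR^2\le r'\le1/R$. Suppose that $m(Y'\cap J\cap S)\le R^{-1/8}r'$ for each grid square $J$ of side $r'$ and each strip $S$ of width $r'/R$. We claim that
\begin{equation}\label{eq:notflat}
\N(X,Y')\ll K^{O(1)}R^{-1/192}.
\end{equation}
Apply \eqref{eq:eight} to $X,Y'$ with $r=hR/r'$ and $\theta=R^{-1/24}$. By the inscribed angle theorem, $z(X)$ lies within $O(1/R)$ of a line through $0$. So does $\supp\eta$. For $\theta\le|w|\le5$, write
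\[
\int v_{J'}(\omega w)\dd\eta(\omega)=\iint P_R(\omega w-a)\dd\eta(\omega)\dd\tilde\mu_{J'}(a).
\]
The inner integral is $O(KR\theta^{-2})$ by \eqref{eq:eta}. It vanishes unless $a$ lies in a strip of width $O(1/R)$, and this strip has $\tilde\mu_{J'}$-mass $O(KR^{-1/8})$. For $|w|\le\theta$ we use \eqref{eq:v}. Thus $Q_{JJ'}\ll K^5(\theta^{-2}R^{-1/8}+\theta)$, which proves \eqref{eq:notflat}.

\textbf{Propagation of the direction.} Put $r_j=R^{-1-j/2}$, and let $p$ be the last index with $r_p\ge hR^2$. The grids of sides $r_j$ are nested, and $p\ll K$. We construct sets $Y=Y_0\supset\dots\supset Y_p$ with the following property. In each square of side $r_j$, the set $Y_j$ is covered by $O(KR^{1/8})$ strips of width $r_j/R$, whose angles with $e_Y$ are at most $1/10+O(jK^2R^{-1/4})$.

For $j=0$, it is enough to take $O(1)$ strips parallel to a nearby tangent of $\Gamma$. Given $Y_j$, work in a square of side $r_{j+1}$. As long as some strip of width $r_{j+1}/R$ contains mass more than $R^{-1/8}r_{j+1}$ of what remains of $Y_j$ in the square, select this strip and remove that part. The process stops after $O(KR^{1/8})$ steps. Let $Y_{j+1}$ be the union of all removed parts.

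A selected strip shares with some strip of level $j$ a subset of $Y$ of mass $\gg K^{-1}R^{-1/4}r_{j+1}$. If their angle is $\varphi$, their intersection has diameter $O(r_{j+1}R^{-1/2}/\varphi)$. Thinness then forces $\varphi\ll K^2R^{-1/4}$, which completes the construction.

Each set $Y_j\setminus Y_{j+1}$ satisfies \eqref{eq:notflat}. As $R\ge K^{100}$ is large, the angles at level $p$ are at most $1/5$.

\textbf{The flat part.} Split $Y_p$ into $O(KR^{1/8})$ sets $Y''$, each using only one strip in each square. Apply \eqref{eq:four} to $X,Y''$ with $r'=r_p$ and $r=hR/r_p\in[R^{-3/2},R^{-1}]$.

The measure $\tilde\mu_I$ is carried by a strip through $0$ of width $O(R^{-1/2})$, whose direction $e'$ is within $1/10$ of $e_X$. The function $v_J$ is supported in $\{e(t+is):|t|\le5,\ |s|\ll1/R\}$, where $e$ is within $1/5$ of $e_Y$. Majorize $\one_{[-5,5]}(t)$ by a function with Fourier support in $[-1,1]$. With $\lambda=\lambda_{IJ}$, we get
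\[
\int F_I(\lambda w)v_J(w)\dd w\ll K^2\sup_s\int_{-5}^5F_I(\lambda e(t+is))\dd t\ll K^2\,\tilde\mu_I\{a:|\re(\lambda ea)|\le1/R\}.
\]
By \eqref{eq:chord}, the angle of $\lambda ee'$ with $\R$ is at most $1/2$. So the strip in the last expression is transverse to the one carrying $\tilde\mu_I$, and it has mass $O(K^2R^{-1/2})$. Hence $\N(X,Y'')\ll K^{O(1)}R^{-1/8}$. Summing the squares over the sets $Y''$ gives $\N(X,Y_p)\ll K^{O(1)}R^{-1/16}$.
\end{proof}

\begin{lem}\label{lem:one}
There is an absolute $c_1\in(0,1)$ such that, if $X\subset\Gamma(\rho)$ for a circle $\Gamma$ and $h\le\rho\le1$, then $\N(X,Y)\ll K^{O(1)}\rho^{c_1}$.
\end{lem}

\begin{proof}
We may assume that $\rho$ is small. Let $\gamma>0$ be a small absolute constant. Lemma \ref{lem:same}, with $R=\rho^{-\gamma/2}$, deals with $Y\cap\Gamma(\rho^\gamma)$.

For any other $y\in Y$, the map $x\mapsto1/(x-y)$ sends $\Gamma$ to a circle of radius at most $\rho^{-\gamma}$, and $X$ into its $O(\rho)$-neighbourhood. A strip of width $t\in[\rho,1]$ meets this neighbourhood inside two discs of radius $O((\rho^{-\gamma}t)^{1/2})$. So Lemma \ref{lem:away} applies with $\kappa=1/2$, $R=\rho^{-1/3}$ and $A\ll K\rho^{-\gamma}$. It gives a positive power of $\rho$ if $\gamma$ is small enough.
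\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
Let $\kappa=c_1/2$ and $A=h^{-\alpha}$, with $\alpha>0$ to be chosen. For each dyadic $\rho\in[h,1]$ in turn, remove from $X$ its intersection with a set $\Gamma(\rho)$, as long as there is one of mass more than $A\rho^\kappa$. For a given $\rho$ we remove $O(KA^{-1}\rho^{-\kappa})$ pieces. By Lemma \ref{lem:one}, all the pieces together contribute
\[
\ll K^{O(1)}A^{-1}\sum_\rho\rho^\kappa\ll K^{O(1)}h^\alpha .
\]
Inside $D(0,1/100)$, the preimage of a strip of width $t$ under $x\mapsto1/(x-y)$ lies within $O(t)$ of a circle. Hence Lemma \ref{lem:away}, with $R=h^{-1/3}$, applies to what is left of $X$. It gives the bound $(KA)^{O(1)}h^{c(\kappa)/3}$. We conclude by taking $\alpha$ small.
\end{proof}

\section{Application to porous sets}

Under the hypotheses of Theorem \ref{thm:uniform}, the points which are straight at most scales form a small number of thin sets. The next proposition deals with the other points. When we count scales, any two of them must differ by a factor of at least $2$.

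\begin{prop}\label{prop:blocked}
For $\nu,\e,\theta\in(0,1)$ there is $\beta>0$ such that the following holds. Let $X$ be $\nu$-porous on scales $h$ to $1$. Suppose that each point of $Y$ is $\e$-blocked for $Y$ at no fewer than $\theta\log_2(1/h)$ scales in $[h,1]$. Then $\|\one_X\B\one_Y\|\ll h^\beta$.
\end{prop}

The blocked scales depend on the point and may have unbounded gaps. So Cohen's theorem does not apply, and we need unique continuation which is local in frequency.

In this section $\hat f$ is the usual unitary Fourier transform on $\R^2$, and $w(D)$ is the Fourier multiplier with symbol $w$. Constants may depend on the parameters fixed in each statement.

\subsection{Unique continuation near one frequency}

As in \cite{BF}, we enlarge a disc on which a function is small, using one frequency scale at a time. The proof of a single step follows the idea of the subharmonicity proof of Kashiwara's watermelon theorem; see \cite{Sj}.

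\begin{lem}\label{lem:step}
For $\e,t_0\in(0,1)$ there are $a,c\in(0,1]$ such that the following holds for large $r$ and all $t\in[t_0,10]$. Suppose that $\|f\|_2\le1$, that $\|f\|_{L^2(D(p,t))}\le e^{-100r}$, and that $0$ is $\e$-blocked for $\supp\hat f$ at scale $r$. Then
\[
|e^{(a/r)\Delta}f|\le e^{-cr}\quad\text{on }D(p,t+c).
\]
\end{lem}

\begin{proof}
Take $p=0$ and $\gamma=\e/100$, and fix a unit vector $n$. For $s\in\C$ put
\[
W_s(x)=\exp\big(-\gamma r\,(|x|^2-t^2-2s(x\cdot n-t))\big).
\]
Then $|W_s|=W_{\re s}$. For real $s\in[0,t]$ the exponent equals $-\gamma r(|x-sn|^2-(t-s)^2)$. So $W_s\le e^{100r}$ everywhere, and outside $D(0,t)$ it is at most $1$ and has bounded $L^2$ norm.

Fix $|\xi|\le\e r/4$. The entire function $H(s)=\widehat{fW_s}(\xi)$ is therefore $O(1)$ on the strip $0\le\re s\le t$. On its right edge,
\[
|H(t+i\tau)|=|\widehat{fW_t}(\xi-2\gamma r\tau n)|,\qquad W_t(x)=e^{-\gamma r|x-tn|^2}.
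\]
Since $0$ is blocked, there is $|\tau_0|\le1/(2\gamma\e)$ such that $\xi-2\gamma r\tau n$ is at distance at least $\e r/2$ from $\supp\hat f$ whenever $|\tau-\tau_0|\le\e/8\gamma$. For these $\tau$, the Gaussian decay of $\hat W_t$ gives $|H(t+i\tau)|\ll e^{-\e^2r/16\gamma}$. By the two constants theorem, $|H(t/2)|\ll e^{-c_0r}$ for some $c_0=c_0(\e,t_0)\in(0,1]$.

Thus $F=fW_{t/2}$ satisfies $\|F\|_2\le2$ and $|\hat F|\ll e^{-c_0r}$ on $D(0,\e r/4)$. By Fourier inversion, for large $r$,
\[
\|e^{(c_0/r)\Delta}F\|_\infty\le e^{-c_0\e^2r/20}.
\]
Put $q=tn/2$, $\lambda=1+4c_0\gamma$ and $a=c_0/\lambda$. Completing the square in the heat kernel gives
\[
(e^{(a/r)\Delta}f)(x)=\lambda\,e^{\gamma r(\lambda|x-q|^2-t^2/4)}\,(e^{(c_0/r)\Delta}F)(q+\lambda(x-q)).
\]
For $|x-q|\le t/2$, the exponent on the right is at most $c_0\gamma^2t^2r\le c_0\e^2r/100$. Hence the required bound holds on $D(q,t/2+c)$ if $c$ is small. As $n$ varies, these discs cover $D(0,t+c)$.
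\end{proof}

\begin{lem}\label{lem:obs}
For $\e,\tau\in(0,1)$ and $t_0\in(0,1/4]$ there is $M$ such that, for every $G\ge1$, the following holds with some $C_1\ge1$. Let $U\subset\R^2$ be such that every unit disc contains a disc of radius $2t_0$ lying in $U$. Let $u\in L^2$, and suppose that each point of a set $Z$ is $\e$-blocked for $(\supp\hat u)(1)$ at $M$ scales in $[1,2^G]$. Then
\[
\int_{\{\xi:\,D(\xi,1)\subset Z\}}|\hat u|^2\le C_1\|\one_Uu\|_2^2+\tau\|u\|_2^2 .
\]
\end{lem}

\begin{proof}
Let $\tau_1>0$. We first find $M$ and $s_0\in(0,1]$ such that
\begin{equation}\label{eq:point}
|e^{s_0\Delta}g(0)|\le e^{100\cdot2^G}\|g\|_{L^2(D(p,t_0))}\,O(s_0^{-1/2})+\tau_1\|g\|_2
\end{equation}
whenever $|p|\le1$ and $0$ is $\e$-blocked for $\supp\hat g$ at $M$ scales in $[1,2^G]$.

Let $\|g\|_2=1$. The left side is $O(s_0^{-1/2})$, so we may assume $\|g\|_{L^2(D(p,t_0))}\le e^{-100\cdot2^G}$. Take $a,c$ from Lemma \ref{lem:step}, and put $q=\lceil5/c\rceil$. If $M$ is large, we can choose blocked scales $r_1>\dots>r_q$ with $r_{j+1}\le cr_j/200$ and $r_q$ as large as we wish. The heat flow preserves Fourier supports and does not increase $L^2$ norms, so we may apply Lemma \ref{lem:step} at these scales successively. We get $|e^{s\Delta}g|\le e^{-cr_q}$ on $D(0,3)$, where $s=\sum_ja/r_j$. If $s\le s_0/2$, it follows that
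\[
|e^{s_0\Delta}g(0)|\ll e^{-cr_q}+s_0^{-1/2}e^{-2/s_0}.
\]
Taking $s_0$ small and then $r_q$ large proves \eqref{eq:point}.

Fix a nonzero Schwartz function $\phi$ with $\hat\phi\ge0$ supported in $D(0,1)$. Fix a Schwartz function $\psi$ with $|\psi|\ge1/2$ on $D(0,1)$ and Fourier support in $D(0,t_0)$. For $x_0\in\R^2$ and $\xi_0\in Z$, apply \eqref{eq:point} to
\[
g(x)=\phi(x)e^{-i\xi_0\cdot x}\,(\psi(D-\xi_0)u)(x+x_0),
\]
with $p$ chosen so that $D(x_0+p,2t_0)\subset U$. On $D(p,t_0)$ the function $g$ is unchanged if $u$ is replaced by $\one_Uu$. Moreover, $e^{s_0\Delta}g(0)=(\psi_1(D-\xi_0)u)(x_0)$, where
\[
\psi_1(\xi)=\frac{\psi(\xi)}{2\pi}\int e^{-s_0|\xi+\zeta|^2}\hat\phi(\zeta)\dd\zeta .
\]
We have $|\psi_1|\gg1$ on $D(0,1)$, uniformly in $s_0$. Now square \eqref{eq:point}, integrate in $x_0$ and $\xi_0$, and use Plancherel's theorem. This gives the lemma with $O_{t_0}(\tau_1^2)$ in place of $\tau$.
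\end{proof}

\subsection{The estimate for the Fourier transform}

We run the induction on scales of \cite{BD18}. A weight in frequency keeps count of the useful scales that are still to come.

\begin{prop}\label{prop:linear}
For $\nu,\e,\theta\in(0,1)$ there is $\beta>0$ such that the following holds. Let $E$ be $\nu$-porous on scales $a/N$ to $a$, where $N\ge2$. Suppose that each point of $F$ is $\e$-blocked for $F$ at no fewer than $\theta\log_2N$ scales in $[1/a,N/a]$. Then $\|\one_E\one_F(D)\|\ll N^{-\beta}$.
\end{prop}

\begin{proof}
We dilate so that $a=1$, and assume that $n=\lfloor\log_2N\rfloor$ is large. After halving $\e$, we may take the blocked scales to be powers of $2$. Let $M$ be given by Lemma \ref{lem:obs} for $\e/2$, $\tau=\theta/32$ and $t_0=\nu/4$. Fix an integer $i_0$ with $2^{i_0}\ge8/\e$.

Call an integer $k\in[0,n]$ \emph{good} for $\xi\in F$ if $\xi$ is blocked at $M$ of the scales $2^i$ with $k+i_0\le i\le k+G$. By double counting, each $\xi\in F$ has at least $\theta n/2$ good integers, provided that $G$ is a large constant. Fix such a $G$, take $C_1$ from Lemma \ref{lem:obs}, and put $c=1/(2C_1)$.

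Let $\ell$ be a large integer, to be chosen last, and write $o(1)$ for quantities tending to $0$ as $\ell\to\infty$. Split $F$ into $2\ell$ parts, according to a residue class modulo $2\ell$ containing the most good integers. We may thus assume that one class $k_0<\dots<k_{J-1}$ in $[0,n]$ contains at least $\theta J/4$ good integers for every $\xi\in F$. Let $F_j$ be the set of $\xi\in F$ for which $k_j$ is good.

Let $\chi_j$ be the convolution of the indicator of $E(\nu2^{-k_j}/4)$ with a probability density whose Fourier support lies in $D(0,2^{k_j+\ell})$. We take these densities to be dilates of one Schwartz function. Then
\[
0\le\chi_j\le1,\qquad\chi_j\ge1-o(1)\text{ on }E,\qquad\chi_j\le\tfrac12\text{ on }U_j=\{\dist(\cdot,E)\ge\nu2^{-k_j}/2\}.
\]
Let $\hat f$ vanish outside $F$, and put $f_j=\chi_0\cdots\chi_{j-1}f$. Then $\supp\hat f_j\subset F(2^{k_j})$. Define
\[
g_j(\xi)=\max\{0,\,1-2^{-k_j}\dist(\xi,F_j)\},\qquad w_j=\prod_{j\le i<J}(1-cg_i)^{1/2}.
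\]

Put $u=w_{j+1}(D)f_j$. By the choice of $i_0$, each point of $Z=F_j(2^{k_j+1})$ is $\e/2$-blocked for $F(2^{k_j+1})$ at $M$ scales in $[2^{k_j},2^{k_j+G}]$. By porosity, Lemma \ref{lem:obs} applies to $u$, $Z$ and $U_j$ after a dilation by $2^{k_j}$. It gives
\begin{equation}\label{eq:gain}
\|\chi_ju\|^2\le\|u\|^2-\tfrac12\|\one_{U_j}u\|^2\le\int(1+c\tau-cg_j)|\hat u|^2\le(1+2c\tau)\|w_j(D)f_j\|^2 .
\end{equation}
We also have
\begin{equation}\label{eq:comm}
\|w_{j+1}(D)\,\chi_j\,w_{j+1}(D)^{-1}-\chi_j\|\ll2^{-\ell}.
\end{equation}
To see this, cut the frequency plane into squares of side $2^{k_j+\ell}$. Multiplication by $\chi_j$ connects each square to only $O(1)$ nearby ones. On these, $w_{j+1}$ is constant up to a factor $1+O(2^{-\ell})$, because $\log w_{j+1}$ has Lipschitz constant $O(2^{-k_j-2\ell})$. So each block of the difference has norm $O(2^{-\ell})$, and \eqref{eq:comm} follows by orthogonality.

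Since $\|u\|\le\sqrt2\,\|w_j(D)f_j\|$, the bounds \eqref{eq:gain} and \eqref{eq:comm} give
\[
\|w_{j+1}(D)f_{j+1}\|\le(1+c\tau+o(1))\,\|w_j(D)f_j\| .
\]
Now $w_J=1$, and $w_0\le(1-c)^{\theta J/8}$ on $F$. For $\ell$ large enough we obtain
\[
\|\one_Ef\|\le(1+o(1))^J\|f_J\|\le e^{-c\theta J/16}\|f\| .
\]
As $J\gg_\ell\log N$, the proposition follows.
\end{proof}

\subsection{Proof of the fractal uncertainty principle}

\begin{proof}[Proof of Proposition \ref{prop:blocked}]
Put $\gamma=\theta/20$. We use only the \emph{coarse} scales $[h^{1/2-2\gamma},h^\gamma]$ and the \emph{fine} scales $[h^{1-\gamma},h^{1/2+2\gamma}]$, which are exchanged by $r\mapsto h/r$. So we may pass to the standard position. After splitting $Y$ in two, we may assume that each point of $Y$ is blocked at $\frac\theta4\log_2(1/h)$ scales in one and the same of these two ranges.

We linearize the phase by the almost orthogonality argument of \cite[\S4]{BD18}. Put $r_1=h^{1/2-\gamma}$. Choose a smooth $\chi$ with $\one_Y\le\chi\le\one_{Y(r_1)}$ and $\partial^\alpha\chi\ll_\alpha r_1^{-|\alpha|}$. For each grid square $I$ of side $h^{1/2}$ meeting $X$, let $T_I$ have kernel $h^{-1}\one_{X\cap I}(x)|x-y|^{i/h}\chi(y)$.

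The $y$-gradient of $\log|x-y|-\log|x'-y|$ has size comparable to $|x-x'|$, and its derivatives are $O(|x-x'|)$. If $I,I'$ are not adjacent, each integration by parts in the kernel of $T_IT_{I'}^*$ therefore gains $h^\gamma$. Hence $\N(X,Y)\ll\max_I\|T_I\|+h$.

Fix $x_I\in X\cap I$ and put $\iota(y)=(x_I-y)/|x_I-y|^2$. For $x\in I$,
\[
\log|x-y|=\log|x_I-y|+(x-x_I)\cdot\iota(y)+O(h),
\]
and the error gives a smooth factor in the variables $((x-x_I)/h^{1/2},y)$. Removing it and changing variables, we find
\begin{equation}\label{eq:lin}
\N(X,Y)\ll\max_I\big\|\one_X\,\one_{h^{-1}\iota(Y(r_1))}(D)\big\|+h .
\end{equation}
Near $Y$, the map $\iota$ changes distances by a factor in $[0.9,1.1]$ and has bounded second derivatives.

Suppose first that the blocked scales are coarse. Such a scale $r$ is much larger than $r_1/\e$. Also $\iota$ is affine on discs of radius $r/\e$ up to an error $O(r^2/\e^2)$, which is much smaller than $\e r$. So each point of $\iota(Y(r_1))$ is $\e/4$-blocked for this set at $\frac\theta4\log_2(1/h)$ coarse scales. As $X$ is porous on the fine scales, Proposition \ref{prop:linear} bounds \eqref{eq:lin}.

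If the blocked scales are fine, we use \eqref{eq:lin} with $X$ and $Y$ exchanged. After a Fourier transform, a dilation and taking adjoints, the norm to bound is that of $\one_E\one_F(D)$, with $E=\iota(X(r_1))$ and $F=-h^{-1}Y$. The set $E$ is porous on the coarse scales, with a constant comparable to $\nu$. So Proposition \ref{prop:linear} applies again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Let $n=\lfloor\log_L(1/h)\rfloor$, and let $\theta\in(0,1/2)$ be a small absolute constant. For $x\in X$, let $S(x)$ be the set of integers $k\in[0,n)$ such that $x$ is $\e$-blocked for $X$ at scale $L^{-k}$. Define $S(y)$ for $y\in Y$ in the same way.

By Proposition \ref{prop:blocked}, the points of $Y$ with $|S(y)|\ge\theta n$ contribute a positive power of $h$. By symmetry, so do the points of $X$ with $|S(x)|\ge\theta n$.

The rest of $X$ is the union of the sets $X_S=\{x:S(x)=S\}$ with $|S|<\theta n$. There are at most $h^{-H(\theta)}$ of them, where $H$ is the binary entropy. The part of $X_S$ in a disc of radius $L^{-k}$ is covered by $L^{1+\sigma}$ discs of radius $L^{-k-1}$ if $k\notin S$, by hypothesis (ii). If $k\in S$, it is covered by $9L^2\le L^6$ such discs. Hence $X_S$ is $K$-thin with $K\ll_Lh^{-\sigma-5\theta}$. The same holds for $Y$.

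By Theorem \ref{thm:thin}, all these pairs of sets together contribute
\[
O\big(h^{\,c-C(\sigma+5\theta)-2H(\theta)}\big).
\]
The exponent is positive when $\sigma$ and $\theta$ are small absolute constants.
\end{proof}

\section{Appendix}

Here we deduce Theorem \ref{thm:compact} from Theorem \ref{thm:uniform} and check its hypothesis in examples.

We use a theorem of Furstenberg \cite[\S5]{Fur}. Let $\mathcal G$ be a nonempty family of nonempty compact subsets of $[0,1]^2$. Assume that it is closed under Hausdorff limits, and that with $A$ it contains all nonempty compact subsets of $(\lambda A+t)\cap[0,1]^2$, for $\lambda\ge1$ and $t\in\R^2$. Let $N_k$ be the largest number of dyadic squares of side $2^{-k}$ met by a member of $\mathcal G$. Then some member has Hausdorff dimension $\lim_kk^{-1}\log_2N_k$.

\begin{proof}[Proof of Theorem \ref{thm:compact}]
For a weak tangent $Z$ of $X$, let $Z^*$ be the union of the lines contained in $Z$. The weak tangents form a compact family, invariant under translations and dilations. The lines meeting $[0,1]^2$ also form a compact family. So Furstenberg's theorem applies to the compact subsets of the sets $Z^*\cap[0,1]^2$, unless these sets are all empty. In both cases, for every large $L$, each $Z^*\cap D(0,1)$ is covered by $L^{1+\sigma}$ discs of radius $1/2L$. Fix one $L$ which works for both $X$ and $Y$.

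We claim that for small $\e$, the set $X(\e h)$ satisfies hypothesis (ii) of Theorem \ref{thm:uniform} for all $h$. Otherwise there are $\e_j\to0$, $h_j\le r_j\le1$ and discs $D(x_j,r_j)$ in which it fails. Each of these discs contains a straight point and $X$ is bounded, so $r_j\ll\e_j$. Along a subsequence, $(X-x_j)/r_j$ tends to a weak tangent $Z$. Every limit of rescaled straight points lies in $Z^*\cap D(0,1)$. For large $j$, the rescaled straight points are therefore all within $1/2L$ of this set, which is a contradiction.

If $X$ is $\nu$-porous and $\e\le\nu/4$, then $X(\e h)$ is $\nu/2$-porous on scales $h$ to $1$. Finally, $X(h)$ is covered by $O(\e^{-2})$ translates of $X(\e h)$. The same is true for $Y$, and we apply Theorem \ref{thm:uniform} to each pair of translates.
\end{proof}

An Ahlfors regular set of dimension $\delta<2$ is porous, and its weak tangents have dimension at most $\delta$. So Theorem \ref{thm:compact} applies if $\delta<1+\sigma$.

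A quasicircle is porous. By compactness of normalized quasiconformal maps, each of its nonempty weak tangents is the image of a line under a homeomorphism of $\C$. Such a curve contains a line only if it equals that line. So $Z^*$ has dimension at most $1$, and Theorem \ref{thm:compact} applies to every pair of quasicircles.

\end{document}
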